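\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\mean}{\mathfrak{m}}

\begin{document}

\title[Spaces without coarsely minimal subspaces.]
{Banach spaces without coarsely or uniformly minimal subspaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every infinite dimensional subspace of Tsirelson's space $T$ has a
further infinite dimensional subspace into which it embeds neither coarsely nor
uniformly. Hence Pe{\l}czy\'nski's minimal subspace problem, solved for linear
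embeddings by Casazza and Odell, also has a negative answer for coarse and for
uniform embeddings. More generally, if $X$ is asymptotically finitely
representable in $L_p$, $1\le p<\infty$, then every coarsely minimal Banach space
which coarsely embeds into $X$ contains some $\ell_r$. Along the way, we prove
that coarse and uniform embeddability of a Banach space into $L_p$ are equivalent
for all finite $p$.
\end{abstract}

\maketitle

\section{Introduction.}\label{SecIntro}

A basic task in the nonlinear geometry of Banach spaces is to decide which
theorems about isomorphic embeddings survive when linearity is dropped (see
\cite{BaL} and \cite{BeL}). To a map $f$ between metric spaces we associate the
moduli
\[\omega_f(t)=\sup_{d(x,y)\le t}d(f(x),f(y))\quad\text{and}\quad
\rho_f(t)=\inf_{d(x,y)\ge t}d(f(x),f(y)),\]
where $\inf\emptyset=\infty$. Then $f$ is a \emph{coarse embedding} if $\omega_f$
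is finite and $\rho_f(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform
embedding} if $\omega_f(t)\to0$ as $t\to0$ and $\rho_f$ is positive on
$(0,\infty)$. A map with both properties is a \emph{strong embedding}.

An infinite dimensional Banach space is \emph{minimal} if it embeds
isomorphically into each of its infinite dimensional subspaces. The spaces $c_0$
and $\ell_r$, $1\le r<\infty$, are minimal, but Tsirelson's original space $T^*$
contains none of them. Pe{\l}czy\'nski asked whether every infinite dimensional
Banach space contains at least some minimal space. The space $T^*$ turned out to
be minimal itself \cite{CJT}, and the counterexample was its dual $T$, described
by Figiel and Johnson in \cite{FJ}.

\begin{thm}[\textbf{P. Casazza and E. Odell, \cite{CO}}]\label{ThmCO}
The space $T$ has no minimal subspace.
\end{thm}

This was extended to strongly asymptotic $\ell_p$ spaces not containing $\ell_p$
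in \cite{DFKO}, and the spaces without minimal subspaces were analyzed in general
in \cite{FR}. On the nonlinear side, Baudier, Lancien and Schlumprecht \cite{BLS}
proved that neither $c_0$ nor any $\ell_r$ embeds coarsely or uniformly into
$T^*$ (see also \cite{BLMS}). This leads to the nonlinear form of
Pe{\l}czy\'nski's problem. Call an infinite dimensional Banach space
\emph{coarsely minimal} (resp. \emph{uniformly minimal}) if it embeds coarsely
(resp. uniformly) into each of its infinite dimensional subspaces. The reader
should be aware that in \cite{BLS} the first term refers to a space which
coarsely embeds into \emph{all} infinite dimensional Banach spaces, and it is
shown there that no infinite dimensional space does so.

\begin{problem}\label{ProbMain}
Does every infinite dimensional Banach space have a coarsely minimal subspace?
Does it have a uniformly minimal subspace?
\end{problem}

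We have not seen Problem \ref{ProbMain} treated in the literature. Its analog for
bi-Lipschitz embeddings reduces to Theorem \ref{ThmCO} by differentiation
\cite{HM}. Coarse and uniform embeddings cannot be linearized, and they do not
even preserve finite dimensional structure. For instance, $L_1$ strongly embeds
into $\ell_2$. Moreover, the following result shows that $\ell_2$ coarsely embeds
into every infinite dimensional subspace of $T$.

\begin{thm}[\textbf{M. Ostrovskii, \cite{O}}]\label{ThmO}
The space $\ell_2$ coarsely embeds into every infinite dimensional Banach space
with an unconditional basis and finite cotype.
\end{thm}

Nevertheless, both questions in Problem \ref{ProbMain} have a negative answer.
Let $T^{(p)}$ be the $p$-convexification of $T$, so that $T^{(1)}=T$.

\begin{thm}\label{ThmT}
Let $1\le p<\infty$. Every infinite dimensional subspace $Y$ of $T^{(p)}$ has an
infinite dimensional subspace into which $Y$ embeds neither coarsely nor
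uniformly.
\end{thm}

Theorem \ref{ThmT} is a consequence of a general result. We say that a Banach
space $X$ is \emph{asymptotically finitely representable in $L_p$} if there is
$C\ge1$ with the following property: for each $n\in\N$, there is a finite
codimensional subspace $X_n\subset X$ all of whose subspaces of dimension at most
$n$ are $C$-isomorphic to subspaces of $L_p$. The space $T^{(p)}$ is an example
(see Lemma \ref{LemmaT}). For $p=2$ these are the asymptotically Hilbertian
spaces, which include all weak Hilbert spaces \cite{P}. Our main result is the
following.

\begin{thm}\label{ThmMain}
Let $1\le p<\infty$, let $X$ be asymptotically finitely representable in $L_p$,
and let $Y$ be an infinite dimensional Banach space which embeds coarsely or
uniformly into $X$. Let $(W_i)_i$ be a sequence of Banach spaces, none of which
coarsely embeds into $L_p$. Then $Y$ has an infinite dimensional subspace into
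which no $W_i$ embeds coarsely or uniformly.
\end{thm}

To apply Theorem \ref{ThmMain}, we must know that certain spaces do not coarsely
embed into $L_p$. Raynaud \cite{Ray} showed that an infinite dimensional space
which \emph{uniformly} embeds into $L_p$ contains some $\ell_r$. For coarse
embeddings, Braga and Swift \cite{BS} obtained an $\ell_r$ spreading model, and
this conclusion does not exclude the spaces $T^{(p)}$. We close this gap as
follows.

\begin{thm}\label{ThmLp}
Let $1\le p<\infty$. A Banach space coarsely embeds into $L_p$ if and only if it
uniformly embeds into $L_p$, and in this case it strongly embeds into $L_p$.
\end{thm}

For $p\le2$, this follows from the work of Aharoni, Maurey and Mityagin
\cite{AMM} and of Randrianarivony \cite{Ran}. The passage from uniform to coarse
embeddings is due to Rosendal \cite{Ro1}, for all $p$. As far as we know, the
converse is new for $p>2$. The same question for arbitrary targets is Problem 1
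of \cite{BaL}.

Together, these theorems identify the coarsely minimal spaces below $X$, up to
mutual coarse embeddability.

\begin{cor}\label{CorMin}
Let $1\le p<\infty$ and let $X$ be asymptotically finitely representable in
$L_p$. If $Y$ is coarsely or uniformly minimal and embeds coarsely or uniformly
into $X$, then $Y$ contains an isomorphic copy of $\ell_r$, for some
$r\in[1,\infty)$. In particular, the following are equivalent.
\begin{enumerate}[(i)]
\item $X$ has a coarsely minimal subspace.
\item $X$ has a uniformly minimal subspace.
\item $X$ contains an isomorphic copy of $\ell_r$, for some $r\in[1,\infty)$.
\end{enumerate}
\end{cor}

The next corollary says that Theorem \ref{ThmO} is optimal for the subspaces of
$T$. It also says that coarse embeddability into Hilbert space cannot be
characterized by a countable list of forbidden Banach spaces.

\begin{cor}\label{CorHilbert}
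The following holds.
\begin{enumerate}[(i)]
\item Let $1\le p\le2$. A Banach space coarsely embeds into every infinite
dimensional subspace of $T^{(p)}$ if and only if it coarsely embeds into
$\ell_2$.
\item Let $(W_i)_i$ be a sequence of Banach spaces which do not coarsely embed
into $\ell_2$. There is a subspace of $T^{(2)}$ which coarsely contains no $W_i$
and which does not coarsely embed into $L_q$ for any $q\in[1,\infty)$.
\end{enumerate}
\end{cor}

Finally, the method produces many incomparable subspaces.

\begin{thm}\label{ThmMany}
Let $1\le p<\infty$. Let $X$ be separable and asymptotically finitely
representable in $L_p$, and assume that $X$ does not coarsely embed into $L_p$.
Then $X$ has continuum many infinite dimensional subspaces, none of which embeds
coarsely or uniformly into another.
\end{thm}

As in the linear theory (see \cite{CO} and \cite{DFKO}), the subspace in Theorem
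\ref{ThmMain} is spanned by a very sparse sequence. The difficulty is that the
sequence must be chosen before the embedding is known, and the modulus $\rho_f$
may grow slowly enough to defeat any estimate which involves a codimension. The
point of the proof is that a finite codimension can be paid for by passing to a
smaller scale in the domain, with only a universal loss in the range.

Section \ref{SecBack} collects notation and known facts. Theorem \ref{ThmLp} is
proved in Section \ref{SecLp}, and the remaining results are proved in Section
\ref{SecSparse}. Section \ref{SecProb} lists what we leave open.

\section{Background.}\label{SecBack}

All Banach spaces are real and all subspaces are closed. From now on,
$p\in[1,\infty)$ is fixed. We write $L_p=L_p[0,1]$, and an \emph{$L_p$-space} is
a space $L_p(\mu)$ for an arbitrary measure $\mu$. The class of $L_p$-spaces is
closed under $\ell_p$-sums and ultrapowers, and every separable subspace of an
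$L_p$-space is linearly isometric to a subspace of $L_p$. Pairs of vectors from
$L_p$-spaces are always given the $\ell_p$-sum norm.

If $F$ is a normed space with $\dim F\le m$, an Auerbach basis of $F$ gives a
linear map $U:F\to\ell_p$ so that
\begin{equation}\label{EqU}
\|v\|\le\|Uv\|\le m\|v\|,\quad\text{for all }v\in F.
\end{equation}
Being an abelian group, every Banach space $W$ carries a translation invariant
mean $\mean$ on $\ell_\infty(W)$. We write $\mean_y$ when the variable of
averaging is $y$.

We use the following case of the theorem of \cite{Ray} on superstable spaces.

\begin{thm}[\textbf{Y. Raynaud, 1983}]\label{ThmRay}
An infinite dimensional Banach space which uniformly embeds into $L_p$ contains
an isomorphic copy of $\ell_r$, for some $r\in[1,\infty)$.
\end{thm}

\subsection{A common weakening of coarse and uniform embeddability.}

If $f$ is defined on a Banach space, subdividing segments shows that
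$\omega_f(t)\le\lceil t/s\rceil\omega_f(s)$, for all $s,t>0$.

For Banach spaces $W$ and $Z$, we write $W\preceq Z$ if for every $K>0$ there are
a map $f:W\to Z$ and numbers $s,t>0$ so that
\begin{equation}\label{EqRatio}
\omega_f(s)\le1\quad\text{and}\quad\rho_f(t)\ge K.
\end{equation}
This says that Rosendal's coarse embeddability ratio of the pair is infinite (see
\cite{Ro2}, and also \cite{Das}). After a dilation of the variable, we may assume
either that $s=1$ or that $t=1$.

If $W$ embeds coarsely or uniformly into $Z$, then scalar multiples of the
embedding show that $W\preceq Z$. If $W\preceq Z$ and $Z$ is separable, then so
is $W$, because \eqref{EqRatio} forces every $t$-separated subset of $W$ to be
countable.

We let $\cE_p$ be the class of Banach spaces $W$ so that, for every $K>0$, some
map $f$ from $W$ into an $L_p$-space satisfies \eqref{EqRatio} for some $s,t>0$.

\subsection{Tsirelson spaces.}

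We refer to \cite{CS} for the definition of $T$. The space $T^{(p)}$ is normed by
$\|x\|=\||x|^p\|_T^{1/p}$. Its unit vectors $(e_i)_i$ form a $1$-unconditional
basis, it has finite cotype, and it contains no $\ell_r$ (see \cite{FJ} and
\cite{CS}). Casazza and Odell proved that $T$ coincides with its modified version
(see \cite{CO} and \cite{CS}, Chapter V). Hence there is $c>0$ so that
\begin{equation}\label{EqDisj}
c\sum_{j=1}^N\|u_j\|^p\le\Big\|\sum_{j=1}^Nu_j\Big\|^p\le\sum_{j=1}^N\|u_j\|^p,
\end{equation}
whenever $u_1,\ldots,u_N\in T^{(p)}$ have disjoint supports contained in
$[N,\infty)$. The following consequence is well known, and the argument goes back
to Johnson \cite{J}.

\begin{lemma}\label{LemmaT}
The space $T^{(p)}$ is asymptotically finitely representable in $L_p$.
\end{lemma}

\begin{proof}
Given $n$, put $N=(4n^2+1)^n$ and $X_n=\overline{\mathrm{span}}\{e_i\mid i\ge
N\}$. Let $x_1,\ldots,x_d$ be an Auerbach basis of a subspace of $X_n$, with
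$d\le n$, and let $u=\sum_i|x_i|$. On the support of $u$, round each coordinate
of $x_i/u$ to a nearest multiple of $1/(2n^2)$, and multiply the result by $u$.
This gives vectors $y_i$ with $\|x_i-y_i\|\le\|u\|/(2n^2)\le1/(2n)$, so
$x_i\mapsto y_i$ defines a $3$-isomorphism. The vectors $y_i$ lie in the span of
at most $N$ disjointly supported restrictions of $u$, and \eqref{EqDisj} applies.
\end{proof}

\section{Coarse and uniform embeddings into $L_p$.}\label{SecLp}

The proof below first makes a coarse embedding equivariant, following \cite{AMM},
\cite{NP} and \cite{Ro1}. The resulting action need not be continuous, but we
show that one of its orbits is. The use of Chebyshev centers to produce uniformly
continuous maps is classical (see \cite{BeL}, Chapter 1), and so are the sums of
dilates in the first and last steps (see, for example, \cite{Ro1}).

\begin{prop}\label{PropLp}
Every separable $W\in\cE_p$ strongly embeds into $L_p$.
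\end{prop}

\begin{proof}
An $L_1$-space with the metric $\|x-y\|^{1/2}$ embeds isometrically into a
Hilbert space, so $\cE_1\subset\cE_2$. Since $L_2$ is linearly isometric to a
subspace of $L_1$, we may assume that $p>1$. We also assume that $W\ne\{0\}$.

For each $j\in\N$, pick a map $f_j$ from $W$ into an $L_p$-space and $t_j>0$ so
that $f_j(0)=0$, $\omega_{f_j}(1)\le1$ and $\rho_{f_j}(t_j)\ge4^j$. Then
$f=(2^{-j}f_j)_j$ takes values in the $\ell_p$-sum $L$ of these spaces. It
satisfies $\omega_f(t)\le1+t$ and $\rho_f(t_j)\ge2^j$, so it is a coarse
embedding.

On the vector lattice $\ell_\infty(W,L)$ of bounded maps $W\to L$, consider the
lattice seminorm
\[\|\xi\|_E=\big(\mean_y\|\xi(y)\|^p\big)^{1/p}.\]
Let $E$ be the Banach lattice obtained by dividing by its kernel and completing.
The identity $\|\xi\|_E^p=\|\xi^+\|_E^p+\|\xi^-\|_E^p$ passes to $E$. So the norm
of $E$ is $p$-additive on disjoint vectors, and $E$ is an $L_p$-space (see
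\cite{LT2}, Theorem 1.b.2). For $x\in W$, the formula
\[(\alpha_x\xi)(y)=\xi(y+x)+f(y+x)-f(y)\]
induces a surjective affine isometry $\alpha_x$ of $E$. We have
$\alpha_x\alpha_{x'}=\alpha_{x+x'}$ and
\begin{equation}\label{EqOrbit}
\rho_f(\|x\|)\le\|\alpha_x0\|_E\le\omega_f(\|x\|).
\end{equation}

Let $\delta_E$ be the modulus of uniform convexity of $E$. Let $S\subset E$ be a
bounded set with Chebyshev center $c$ and Chebyshev radius $r>0$. If $S$ lies in
a ball with center $c'$ and radius $r'$, then $r'\ge r$, and each point of $S$ is
within $r'(1-\delta_E(\|c-c'\|/r'))$ of $(c+c')/2$. The minimality of $r$ gives
\begin{equation}\label{EqCenter}
\delta_E\Big(\frac{\|c-c'\|}{r'}\Big)\le1-\frac r{r'}.
\end{equation}

For $t>0$, let $c_t$ and $r(t)$ be the Chebyshev center and radius of
\[S_t=\{\alpha_x0\mid\|x\|\le t\}.\]
The function $r$ is nondecreasing, and it is positive for large $t$. Hence we can
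fix $t$ so that $r(t)>0$ and $r$ is continuous at $t$. If $\|x\|\le\eps$, then
$\alpha_xS_t$ has center $\alpha_xc_t$ and radius $r(t)$, and it is contained in
$S_{t+\eps}$. By \eqref{EqCenter},
\[\delta_E\Big(\frac{\|\alpha_xc_t-c_{t+\eps}\|}{r(t+\eps)}\Big)
\le1-\frac{r(t)}{r(t+\eps)}.\]
The right hand side tends to $0$ with $\eps$, and $E$ is uniformly convex.
Applying this both to $x$ and to $0$, we obtain
\[\lim_{\eps\to0}\ \sup_{\|x\|\le\eps}\|\alpha_xc_t-c_t\|=0.\]

Put $g(x)=\alpha_xc_t-c_t$. Then $\|g(x)-g(y)\|=\|g(x-y)\|$, so $g$ is uniformly
continuous. Also, $\|g(x)\|$ differs from $\|\alpha_x0\|$ by at most $2\|c_t\|$,
so $g$ is a coarse embedding by \eqref{EqOrbit}.

Finally, define $G:W\to\ell_p(E)$ by $G(x)=(2^{-j}g(jx))_j$. For all $\tau>0$,
\[\omega_G(\tau)\le\sum_j2^{-j}\omega_g(j\tau)\quad\text{and}\quad
\rho_G(\tau)\ge\sup_j2^{-j}\rho_g(j\tau).\]
Since $\omega_g(j\tau)\le j\omega_g(\tau)$, the map $G$ is a strong embedding.
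Its range is separable, so we may regard it as a map into $L_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLp}]
If $W$ embeds coarsely or uniformly into $L_p$, then $W\preceq L_p$. So $W$ is
separable and belongs to $\cE_p$, and Proposition \ref{PropLp} applies.
\end{proof}

\section{Restrictions on embeddings into sparse subspaces.}\label{SecSparse}

The proof of Theorem \ref{ThmMain} plays the following two notions against each
other.

\begin{defi}
Let $\delta,R,K>0$ and $n\in\N$.
\begin{enumerate}[(i)]
\item A finite metric space $A$ is a \emph{$(\delta,K)$-obstruction} if no map
$g:A\to L_p$ satisfies both $\omega_g(\delta)\le1$ and $\rho_g(1)\ge K$.
\item A Banach space is \emph{$(n,R,K)$-good} if each of its subsets $S$ with at
most $n$ elements admits a map $\varphi:S\to L_p$ with $\omega_\varphi(1)\le1$
and $\rho_\varphi(R)\ge K$.
\end{enumerate}
\end{defi}

Clearly, subspaces of an $(n,R,K)$-good space are $(n,R,K)$-good. In the first
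lemma, it is essential that $K$ does not depend on $\delta$.

\begin{lemma}\label{LemmaObs}
If $W\notin\cE_p$, there is $K>0$ so that $W$ contains a $(\delta,K)$-obstruction
for every $\delta>0$.
\end{lemma}

\begin{proof}
Choose $K$ for which the condition defining $\cE_p$ fails. Suppose that $W$
contains no $(\delta,K)$-obstruction, for some $\delta>0$. Then each finite set
$A\subset W$ containing $0$ admits $g_A:A\to L_p$ with $g_A(0)=0$,
$\omega_{g_A}(\delta)\le1$ and $\rho_{g_A}(1)\ge K$. Let $\mathcal U$ be an
ultrafilter on the family of these sets which contains $\{A\mid x\in A\}$, for
all $x\in W$.

Given $x\in W$, join $0$ to $x$ by a finite chain with steps of length at most
$\delta$. Since $\mathcal U$-almost every $A$ contains this chain, $\|g_A(x)\|$
is bounded on a set in $\mathcal U$. So $g(x)=(g_A(x))_{\mathcal U}$ defines a
map into the ultrapower $(L_p)_{\mathcal U}$. It satisfies $\omega_g(\delta)\le1$
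and $\rho_g(1)\ge K$, contrary to the choice of $K$.
\end{proof}

The next lemma splits a map along a finite codimensional subspace. The
codimension enters the Lipschitz constant, but it does not enter the additive
error.

\begin{lemma}\label{LemmaSplit}
Let $W$ and $Z$ be Banach spaces, let $m\in\N$, and let $Z_0\subset Z$ be a
subspace of codimension at most $m$. Let $f:W\to Z$ satisfy $\omega_f(s)\le1$,
where $s>0$. Then there are a subspace $F\subset Z$ with $\dim F\le m$, a
$(4m^2/s)$-Lipschitz map $h:W\to F$, and a map $k:W\to Z_0$ so that, for all
$x,y\in W$,
\begin{equation}\label{EqSplit}
\Big|\|f(x)-f(y)\|-\|k(x)-k(y)\|\Big|\le4+\|h(x)-h(y)\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $Q:Z\to Z/Z_0$ be the quotient map and $d=\dim Z/Z_0$. If $d=0$, take $k=f$
and $h=0$. Otherwise, identify $Z/Z_0$ with $\R^d$ through an Auerbach basis.
Then the Euclidean norm $|\cdot|$ and the quotient norm satisfy
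$|v|\le\sqrt d\|v\|$. Lifting the basis vectors to vectors of norm at most $2$,
we get a linear map $J:\R^d\to Z$ with $QJ=\mathrm{Id}$ and
$\|Jv\|\le2\sqrt d|v|$. Let $F=J(\R^d)$.

For $x\in W$ and $r\ge0$, let $C(x,r)$ be the closed convex hull of
$\{Qf(z)\mid\|z-x\|\le r\}$. This is a compact set, with support function
\[\sigma(x,r,u)=\sup\{\langle Qf(z),u\rangle\mid\|z-x\|\le r\}.\]
Let $\nu$ be the uniform probability measure on the sphere $S^{d-1}$. The Steiner
point $d\int\sigma(x,r,u)u\,d\nu(u)$ of $C(x,r)$ belongs to $C(x,r)$ (see
\cite{Sch}). Define
\[a(x)=\frac ds\int_0^s\int_{S^{d-1}}\sigma(x,r,u)\,u\,d\nu(u)\,dr.\]
The integral exists because $\sigma$ is nondecreasing in $r$ and continuous in
$u$. As $a(x)$ is an average of points of $C(x,s)$, we have
\begin{equation}\label{EqClose}
\|a(x)-Qf(x)\|\le1.
\end{equation}

Suppose that $\tau=\|x-y\|\le s$, and let $u\in S^{d-1}$. Since
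$\sigma(y,r,u)\le\sigma(x,r+\tau,u)$,
\begin{align*}
\int_0^s\big(\sigma(y,r,u)-\sigma(x,r,u)\big)dr
&\le\int_s^{s+\tau}\sigma(x,r,u)\,dr-\int_0^\tau\sigma(x,r,u)\,dr\\
&\le\tau\big(\sigma(x,2s,u)-\sigma(x,0,u)\big)\le2\sqrt d\,\tau.
\end{align*}
The same holds with $x$ and $y$ interchanged, so $|a(x)-a(y)|\le2d^{3/2}\tau/s$.
Subdividing segments, we conclude that $h=J\circ a$ is $(4d^2/s)$-Lipschitz on
$W$.

By \eqref{EqClose}, $\|Q(f(x)-h(x))\|\le1$. Hence we can choose $k(x)\in Z_0$
with $\|f(x)-h(x)-k(x)\|\le2$, and \eqref{EqSplit} follows.
\end{proof}

\begin{lemma}\label{LemmaKey}
Suppose that $Z$ has an $(n,R,2K)$-good subspace $Z_0$ of codimension at most
$m$. Let $f:W\to Z$ satisfy
\[\omega_f(s)\le1\quad\text{and}\quad\rho_f(1)\ge6R+2K+4.\]
Then $W$ contains no $(s/(4m^3),K)$-obstruction with at most $n$ elements.
\end{lemma}

\begin{proof}
Let $F$, $h$ and $k$ be given by Lemma \ref{LemmaSplit}, and let $U:F\to\ell_p$
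be as in \eqref{EqU}. Let $A\subset W$ have at most $n$ elements. As $Z_0$ is
$(n,R,2K)$-good, there is $\varphi:\frac16k(A)\to L_p$ with
$\omega_\varphi(1)\le1$ and $\rho_\varphi(R)\ge2K$. For $x\in A$, put
\[g(x)=\frac12\Big(\varphi\big(\tfrac16k(x)\big),\,Uh(x)\Big).\]
We regard $g$ as a map into $L_p$.

If $\|x-y\|\le s/(4m^3)$, then $\|h(x)-h(y)\|\le1/m$, and \eqref{EqSplit} gives
$\|k(x)-k(y)\|\le6$. Therefore $\|g(x)-g(y)\|\le1$.

If $\|x-y\|\ge1$, then \eqref{EqSplit} gives
\[\|k(x)-k(y)\|+\|h(x)-h(y)\|\ge6R+2K.\]
So either $\|k(x)-k(y)\|\ge6R$ or $\|h(x)-h(y)\|\ge2K$. In both cases,
$\|g(x)-g(y)\|\ge K$. Thus $A$ is not an $(s/(4m^3),K)$-obstruction.
\end{proof}

It remains to find good subspaces. For subspaces of $X$, they are supplied by the
definition of asymptotic finite representability. For a space which only embeds
nonlinearly into $X$, we need one more lemma.

\begin{lemma}\label{LemmaFlat}
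Let $Y$ be an infinite dimensional Banach space, let $F$ be a finite dimensional
normed space, and let $h:Y\to F$ be Lipschitz. Let $n\in\N$ and $\eps>0$. There
is an infinite dimensional subspace $Y_0\subset Y$ with the following property:
for every $S\subset Y_0$ with at most $n$ elements, there is $y\in Y$ so that
\[\|h(y+a)-h(y+b)\|\le\eps\|a-b\|,\quad\text{for all }a,b\in S.\]
\end{lemma}

\begin{proof}
Let $L$ be the Lipschitz constant of $h$ and $m=\dim F$. For $w\in Y$, put
\[D(w)=\mean_y\|h(y+w)-h(y)\|.\]
By invariance of the mean, $D$ is even and subadditive, and clearly
$D(w)\le L\|w\|$. So $2^jD(2^{-j}w)$ increases with $j$ to a limit $q(w)$, and
\[D(w)\le q(w)\le L\|w\|.\]
The function $q$ is even, subadditive and continuous, and $q(2w)=2q(w)$. Hence it
is convex. Then $q(tw)/t$ is nondecreasing in $t>0$ and unchanged when $t$ is
doubled, so it is constant. Thus $q$ is a seminorm.

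We claim that $q$ is not equivalent to the norm on any infinite dimensional
subspace. Let $N\ge2$. By Dvoretzky's theorem, such a subspace contains an
$N$-dimensional subspace with a Euclidean norm $|\cdot|$ satisfying
$\|w\|\le|w|\le2\|w\|$. Let $\nu$ be the uniform probability measure on its
Euclidean unit sphere. Fix $y\in Y$ and $t>0$. With respect to an Auerbach basis
of $F$, each coordinate of
\[w\mapsto h(y+tw/2)-h(y-tw/2)\]
is an odd $Lt$-Lipschitz function on this sphere. By the Poincar\'e inequality on
the sphere, its $L_2(\nu)$-norm is at most $Lt/\sqrt{N-1}$. Therefore
\[\int\|h(y+tw/2)-h(y-tw/2)\|\,d\nu(w)\le\frac{mLt}{\sqrt{N-1}}.\]
As an element of $\ell_\infty(Y)$, the integrand depends continuously on $w$, so
$\mean_y$ commutes with the integral. This gives
$\int D(tw)\,d\nu(w)\le mLt/\sqrt{N-1}$. Taking $t=2^{-j}$ and using monotone
convergence, we get $\int q\,d\nu\le mL/\sqrt{N-1}$. Since $\|w\|\ge1/2$ on the
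sphere and $N$ is arbitrary, the claim follows.

By a standard property of strictly singular operators (see \cite{LT1},
Proposition 2.c.4), there is an infinite dimensional subspace $Y_0$ on which
$q(w)\le\eps\|w\|/n^2$. If $S\subset Y_0$ has at most $n$ elements, then
\[\mean_y\sum_{\substack{a,b\in S\\a\ne b}}\frac{\|h(y+a)-h(y+b)\|}{\|a-b\|}
=\sum_{\substack{a,b\in S\\a\ne b}}\frac{D(a-b)}{\|a-b\|}<\eps.\]
So the sum on the left is smaller than $\eps$ for some $y\in Y$.
\end{proof}

\begin{lemma}\label{LemmaGood}
Let $X$ be asymptotically finitely representable in $L_p$, and let $Y\preceq X$.
For every $K>0$ there is $R>0$ so that, for all $n\in\N$, every infinite
dimensional subspace of $Y$ has an infinite dimensional $(n,R,K)$-good subspace.
\end{lemma}

\begin{proof}
Let $C$ and $(X_n)_n$ be as in the definition of asymptotic finite
representability. Choose $f:Y\to X$ and $R>0$ so that
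\[\omega_f(1)\le1\quad\text{and}\quad\rho_f(R)\ge14CK+4.\]
Fix $n$ and an infinite dimensional subspace $Y'\subset Y$, and let $m\in\N$
bound the codimension of $X_n$. Lemma \ref{LemmaSplit}, applied to the
restriction of $f$ to $Y'$, gives a Lipschitz map $h:Y'\to F$ and a map
$k:Y'\to X_n$. Let $Y_0\subset Y'$ be given by Lemma \ref{LemmaFlat} for $h$, $n$
and $\eps=1/m$. We show that $Y_0$ is $(n,R,K)$-good.

Let $S\subset Y_0$ have at most $n$ elements, and pick $y\in Y'$ so that $h$ is
$(1/m)$-Lipschitz on $y+S$. The span of $k(y+S)$ is a subspace of $X_n$ of
dimension at most $n$. So there is a linear map $V$ from it into $L_p$ with
$\|v\|\le\|Vv\|\le C\|v\|$. With $U$ as in \eqref{EqU}, define
\[\varphi(a)=\frac1{7C}\big(Vk(y+a),\,Uh(y+a)\big),\quad a\in S.\]

If $\|a-b\|\le1$, then $\|h(y+a)-h(y+b)\|\le1/m$, and
$\|k(y+a)-k(y+b)\|\le6$ by \eqref{EqSplit}. So
$\|\varphi(a)-\varphi(b)\|\le(6C+1)/(7C)\le1$.

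If $\|a-b\|\ge R$, then by \eqref{EqSplit} one of the numbers
$\|k(y+a)-k(y+b)\|$ and $\|h(y+a)-h(y+b)\|$ is at least $7CK$. So
$\|\varphi(a)-\varphi(b)\|\ge K$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{ThmMain}]
The subspace we construct is separable, so we may discard every nonseparable
$W_i$. By Proposition \ref{PropLp}, none of the remaining spaces belongs to
$\cE_p$. Let $K_i$ be given by Lemma \ref{LemmaObs} for $W_i$. Since
$Y\preceq X$, Lemma \ref{LemmaGood} applied to $2K_i$ gives a number $R_i$. For
each $m\in\N$, choose a $(1/(4m^4),K_i)$-obstruction $A_{i,m}\subset W_i$. Then
choose $n_m\in\N$ so that $|A_{i,m}|\le n_m$, for all $i\le m$.

By repeated use of Lemma \ref{LemmaGood}, there are infinite dimensional
subspaces $Y\supset Y_1\supset Y_2\supset\ldots$ so that $Y_m$ is
$(n_m,R_i,2K_i)$-good, for all $i\le m$. Pick linearly independent vectors
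$z_m\in Y_m$, and let $Z$ be their closed linear span. Since $z_j\in Y_m$ for all
$j\ge m$, the subspace $Z\cap Y_m$ has codimension at most $m$ in $Z$.

Suppose that some $W_i$ embeds coarsely or uniformly into $Z$. Then there are
$f:W_i\to Z$ and $s>0$ with
\[\omega_f(s)\le1\quad\text{and}\quad\rho_f(1)\ge6R_i+2K_i+4.\]
Take $m\ge\max\{i,1/s\}$, so that $\omega_f(1/m)\le1$. By Lemma \ref{LemmaKey},
$W_i$ contains no $(1/(4m^4),K_i)$-obstruction with at most $n_m$ elements. This
contradicts the choice of $A_{i,m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmT}]
The space $Y$ contains no $\ell_r$. By Theorem \ref{ThmLp} and Theorem
\ref{ThmRay}, it does not coarsely embed into $L_p$. In view of Lemma
\ref{LemmaT}, Theorem \ref{ThmMain} applies with $X=T^{(p)}$ and $W_i=Y$, for all
$i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorMin}]
If $Y$ did not coarsely embed into $L_p$, then Theorem \ref{ThmMain} with $W_i=Y$
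would show that $Y$ is neither coarsely nor uniformly minimal. So $Y$ coarsely
embeds into $L_p$, and it contains some $\ell_r$ by Theorem \ref{ThmLp} and
Theorem \ref{ThmRay}. In particular, each of (i) and (ii) implies (iii). The
converse implications hold because $\ell_r$ is minimal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorHilbert}]
(i) If $W$ coarsely embeds into every infinite dimensional subspace of $T^{(p)}$,
then it coarsely embeds into $L_p$, by Theorem \ref{ThmMain}. As $p\le2$, the
space $L_p$ with the metric $\|x-y\|^{p/2}$ embeds isometrically into $\ell_2$.
So $W$ coarsely embeds into $\ell_2$. Conversely, every infinite dimensional
subspace of $T^{(p)}$ contains an unconditional basic sequence and has finite
cotype, so it coarsely contains $\ell_2$ by Theorem \ref{ThmO}.

(ii) Apply Theorem \ref{ThmMain} with $p=2$ and $X=Y=T^{(2)}$. The resulting
subspace contains no $\ell_r$. So it coarsely embeds into no $L_q$, by Theorem
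\ref{ThmLp} and Theorem \ref{ThmRay}.
\end{proof}

\subsection{Incomparable subspaces.}

For Theorem \ref{ThmMany}, we need obstructions in all finite codimensional
subspaces, with a single constant.

\begin{lemma}\label{LemmaTail}
If $X\notin\cE_p$, there is $K>0$ so that every finite codimensional subspace of
$X$ contains a $(\delta,K)$-obstruction, for every $\delta>0$.
\end{lemma}

\begin{proof}
Let $K_0$ be given by Lemma \ref{LemmaObs} for $X$, and put $K=2K_0$. Suppose
that a subspace $H\subset X$ of codimension at most $m$ contains no
$(\delta,K)$-obstruction. Dilating finite subsets of $H$ by the factor $\delta$,
we see that $H$ is $(n,1/\delta,2K_0)$-good, for all $n$. Let
$\lambda=6/\delta+2K_0+4$, and apply Lemma \ref{LemmaKey} to
$f=\lambda\,\mathrm{Id}_X$ and $s=1/\lambda$. It follows that $X$ contains no
$(1/(4\lambda m^3),K_0)$-obstruction of any cardinality, a contradiction.
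\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMany}]
By Proposition \ref{PropLp}, $X\notin\cE_p$. Let $K$ be given by Lemma
\ref{LemmaTail}. Let $C$ and $(X_n)_n$ be as in the definition of asymptotic
finite representability, and put $R=2CK$. Using linear embeddings into $L_p$, we
see that $X_n$ is $(n,R,2K)$-good.

We choose finite codimensional subspaces $X=H_1\supset H_2\supset\ldots$ and
finite sets $A_j\subset H_j$ by induction. Given $H_j$ and $A_1,\ldots,A_{j-1}$,
put
\[m_j=j+\sum_{i<j}|A_i|,\]
and let $A_j\subset H_j$ be a $(1/(4m_j^4),K)$-obstruction. Then let $H_{j+1}$ be
a finite codimensional subspace of $H_j\cap X_{|A_j|}$ which meets the span of
$A_1\cup\ldots\cup A_j$ only in $0$.

For an infinite set $M\subset\N$, let $Z_M$ be the closed linear span of
$\bigcup_{j\in M}A_j$. Every obstruction has at least two points, so $Z_M$ is
infinite dimensional. Let $M$ and $N$ be infinite sets with $M\setminus N$
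infinite, and suppose that $Z_M\preceq Z_N$. Pick $f:Z_M\to Z_N$ and $s>0$ with
$\omega_f(s)\le1$ and $\rho_f(1)\ge6R+2K+4$. Take $j\in M\setminus N$ with
$j\ge1/s$, so that $\omega_f(1/m_j)\le1$.

As $j\notin N$, the subspace $Z_N\cap H_{j+1}$ has codimension at most $m_j$ in
$Z_N$, and it is $(|A_j|,R,2K)$-good. By Lemma \ref{LemmaKey}, the set
$A_j\subset Z_M$ is not a $(1/(4m_j^4),K)$-obstruction, a contradiction. To
finish, let $M$ run through an almost disjoint family of continuum many infinite
subsets of $\N$.
\end{proof}

\section{Problems.}\label{SecProb}

Problem \ref{ProbMain} asks for a coarsely minimal \emph{subspace}. One may ask
for less, and our results do not settle this weaker question.

\begin{problem}\label{ProbBelow}
Does every infinite dimensional Banach space coarsely contain a coarsely minimal
Banach space?
\end{problem}

Since $\ell_2$ coarsely embeds into every $\ell_r$, Corollary \ref{CorMin} shows
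that a space which is asymptotically finitely representable in $L_p$ has this
property exactly when it coarsely contains $\ell_2$. So, for these spaces,
Problem \ref{ProbBelow} is a case of the following question, which asks whether
unconditionality is needed in Theorem \ref{ThmO}.

\begin{problem}
Does $\ell_2$ coarsely embed into every infinite dimensional Banach space of
finite cotype?
\end{problem}

In the class covered by Corollary \ref{CorMin}, a space has a coarsely minimal
subspace if and only if it has a minimal one. We do not know whether this holds
in general.

\begin{problem}
Is there a coarsely minimal, or uniformly minimal, Banach space with no minimal
subspace?
\end{problem}

\end{document}
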